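\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\V}{\mathbb V}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\val}{\operatorname{val}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
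\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Projective moduli of varieties with ample divisors]
{Projective moduli of varieties with ample divisors: $\ZZ$-stability in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the varieties containing a given polarized variety as an ample divisor have a
projective moduli space once the cones pinched at the vertex are discarded. The divisor can be
reducible and can vary in a family, the characteristic is arbitrary, and the only hypothesis is
that the affine cone over the divisor has no translations. We also determine the stable objects
in every GIT chamber. By iterating the construction we obtain, in every dimension, projective
modular compactifications over $\Z$ of the moduli of smooth polarized varieties with a flag of
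hyperplane sections. In dimension one these are Smyth's spaces of $\ZZ$-stable curves.
\end{abstract}

\maketitle

\section*{Introduction}

One would like a compactified moduli space to be projective and also to have a geometric
description of its points. Johnson and Polishchuk \cite{JP} achieved both for several birational
models of $\MM_{2,2}$. They found the stable curves in each GIT chamber for the moduli of curves
with nonspecial divisors, and related one chamber to Smyth's stack $\ov\MM_{2,2}(\ZZ)$. From this
they deduced that the coarse space of the latter is projective over $\Q$.

In these models the marked points are smooth and form an ample divisor, and the singularities away
from this divisor are essentially unrestricted. Compact moduli in higher dimension are usually
built in the opposite way, by restricting the singularities \cite{K-book}. Properness then rests on
semistable reduction and the minimal model program, which are not available in general outside
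characteristic zero (see \cite{ABP} for surfaces). We show that the approach through ample divisors
works in all dimensions over $\Z$, and that it needs neither tool.

Let $X$ be a reduced connected projective scheme and $Y\subset X$ a reduced connected ample Cartier
divisor of positive dimension, with normal bundle $N$. We call $X$ an \emph{extension} of $(Y,N)$.
It is \emph{conical} if it is obtained from the projective cone over $(Y,N)$ by replacing the local
ring of the vertex with a subring of finite colength.

The basic result is Theorem \ref{main-thm}. Given any flat family of pairs $(Y,N)$ whose affine
cones have no translations, the nonconical extensions with a fixed Hilbert function form a stack
which is proper over the base and has a relatively projective coarse space. The hypothesis holds
if no component of $Y$ is covered by lines, and every nonconical extension inherits it. Thus a
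projective moduli space of such pairs gives rise to projective moduli spaces in the next dimension.

Starting from $\ov\MM_{g,n}(\ZZ)$ we get the following (Theorem \ref{ladder-thm}). A \emph{ladder}
is a chain of reduced projective schemes
$$\{p_1,\ldots,p_n\}=X_0\subset X_1\subset\cdots\subset X_d,$$
connected for $i\ge1$, in which $X_{i-1}$ is an ample Cartier divisor on $X_i$ and all these
divisors are cut out by sections of the restrictions of one line bundle $L$ on $X_d$. It is
\emph{stable} if $(X_1,p_1,\ldots,p_n)$ is $\ZZ$-stable and no $X_i$ with $i\ge 2$ is a conical
extension of $X_{i-1}$. \emph{Stable ladders with a fixed Hilbert polynomial form a proper stack
over $\Z$ with a projective coarse space.} General hyperplane sections of any smooth projective
variety of degree at least $3$ form a stable ladder, whatever its canonical class. The case $d=1$,
which starts the induction, contains the projectivity theorem of \cite{JP}.

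Starting from Deligne--Mumford stable curves instead, we compactify over $\Z$ the moduli of pairs
consisting of a surface of general type and a smooth pluricanonical curve. The same applies to K3,
abelian and del Pezzo pairs (Theorem \ref{surface-thm}).

We also describe the other GIT chambers (Theorem \ref{GIT-thm}). They are governed by the number
$$w(X)=\sum_{j\ge0}\bigl(h^0(X,\OO(jY))-\chi(X,\OO(jY))\bigr),$$
whose analog for a pointed curve is the sum of the Weierstrass gaps. On lowering the parameter
past a wall $\theta$, the extensions with $w=\theta$ are replaced by certain conical ones. This is
parallel to the replacement of the Weierstrass divisor by a union of two osculating $\P^1$'s in
\cite{JP}.

The closest earlier work is Pinkham's theory of deformations of negative weight \cite{Pink} (see
also \cite[Appendix]{Loo}). It parametrizes the extensions for which the associated graded ring of
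$\OO(X\setminus Y)$ is fixed. The difficulty here is that this ring jumps in families, so that a
stable limit is reached only through a chain of different cones. Alexeev and Knutson \cite{AK}
constructed proper moduli of reduced schemes with a finite map to a fixed projective space; for
projectivity in characteristic zero see \cite{HHJR}. Our objects carry no such map. Moduli of
surfaces with canonical hyperplane sections are also studied in \cite{Tran}.

The proofs use several known ideas. The choice of splittings in Section \ref{deg-sec} is a
substitute, valid in all characteristics, for the canonical generators used in \cite{JP}. It is
close to the slice arguments for graded unipotent groups in \cite{BDHK}. Chains of $\G_m$-orbits
are used as in \cite{BBS}, the auxiliary stack of Section \ref{proj-sec} is a master space in the
sense of \cite{Th}, and ampleness comes from Koll\'ar's lemma \cite{K-proj}.

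The divisors are an essential part of the data: we do not compactify the moduli of unmarked
varieties. We also make no claim about the singularities of the limits beyond reducedness, and our
stacks can have components containing no smooth objects.

\medskip

{\it Convention}. The base $S$ is an algebraic stack with finite diagonal, of finite type over $\Z$
or over a field. Such a stack has a coarse space $S^c$ \cite{KM} and a finite cover by a scheme
\cite[Thm.\ 2.7]{EHKV}. Some power of any line bundle descends to the coarse space, and ampleness
refers to this descent. We denote by $k$ an algebraically closed field. Discrete valuation rings in
the proofs are complete with algebraically closed residue field, which is enough for the valuative
criteria.

\section{Moduli stacks of extensions}

\subsection{Sharp polarizations}

By a \emph{polarized variety} $(Y,N)$ over $k$ we mean a reduced connected projective scheme of
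positive dimension with an ample line bundle. We also allow $Y$ to be a reduced connected
cyclotomic stack of positive dimension with a polarizing line bundle, in the sense of \cite{AH}.
Serre vanishing, and cohomology and base change, hold for these as for schemes
\cite[Sec.\ 2.4]{AH}. This generality is needed only in Section \ref{surf-sec}.

Set $B=\bigoplus_{j\ge0}H^0(Y,N^j)$, let $o\in\Spec B$ be the vertex, and let
$P=\Spec B\setminus\{o\}$. Then $Y=[P/\G_m]$, the ring $B$ is reduced, and $B_0=k$. Since negative
powers of $N$ have no sections, $B=\OO(P)$.

\begin{defi}
A \emph{translation} of $B$ is an algebra automorphism $u$ such that $u(b)-b\in B_{<j}$ for all
$j$ and all $b\in B_j$. We call $(Y,N)$ \emph{sharp} if the identity is the only translation.
\end{defi}

Infinitesimal translations, which occur in positive characteristic, are allowed. For a translation
$u$ and $t\in k$ set
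$$u_t(b)=\sum_i t^{j-i}u(b)_i,\qquad b\in B_j,$$
where $u(b)_i$ is the component of degree $i$. For $t\ne0$ this is a conjugate of $u$ by the
$\G_m$-action. So $(u_t)$ is a family of translations with $u_1=u$ and $u_0=1$.

\begin{lem}\label{sharp-lem}
If $(Y,N)$ is not sharp, then through a general point of some component of $Y$ there is a
nonconstant map $f$ from $\P^1$ to the coarse space of $Y$, such that $\deg f^*N\le1$ and at most
one point of $\P^1$ maps to the singular locus of $Y$.
\end{lem}

\begin{proof}
Let $u$ be a translation and $y\in P$ a smooth point. The formula
$b\mapsto\sum_i t^{j-i}\tau^iu(b)_i(y)$ defines a graded homomorphism $B\to k[t,\tau]$,
corresponding to the map $(t,\tau)\mapsto u_t(\tau y)$. It induces a map $f_y$ from $\P^1$ to the
coarse space, passing through the image of $y$, with $\deg f_y^*N\le1$. For $\tau\neq0$ the point
$u_t(\tau y)$ is a smooth point of $\Spec B$. If $Y$ is singular then so is $o$, and hence only the
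point $\tau=0$ can map to the singular locus of $Y$.

Suppose $f_y$ is constant for a dense set of $y$. Then every $u_t$ preserves the closures of the
orbits $\G_my$ for these $y$, so it fixes their common point $o$. Thus $t\mapsto u_t(y)$ maps
$\A^1$ to $\G_my\simeq\G_m$ and is constant. Hence $u=1$.
\end{proof}

From now on we fix a flat proper family $(Y,N)$ over $S$ whose geometric fibers are sharp polarized
varieties. We use the same letters for its pull-backs.

\subsection{Extensions and their boundedness}

\begin{defi}
An \emph{extension} over an $S$-scheme $T$ consists of
\begin{itemize}
\item a flat proper family $\pi:X\to T$ of cyclotomic stacks with reduced connected geometric
fibers, containing $Y$ as a Cartier divisor such that $\OO_X(Y)$ is polarizing;
\item a line bundle $\psi$ on $T$ and an isomorphism $\OO_X(Y)|_Y\simeq N\otimes\psi^{-1}$.
\end{itemize}
A \emph{framing} is a nowhere vanishing section $v$ of $\psi$.
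\end{defi}

The complement $X\setminus Y$ is affine over $T$. If $Y$ is a scheme then so is $X$, and $Y$ is
simply a relatively ample divisor on it.

Set $F_j=\pi_*\OO_X(jY)$ and $A=\bigcup_jF_j$, so that $X\setminus Y=\Spec A$. Restriction to $Y$
gives the \emph{leading term} maps $F_j\to\pi_*N^j\otimes\psi^{-j}$. One recovers $X$ as the stacky
$\Proj$ of the Rees algebra $\bigoplus F_j$, and $Y$ as the zero locus of the element $x=1\in F_1$.
An isomorphism of extensions is a pair of isomorphisms, of the filtered algebras and of the bundles
$\psi$, compatible with leading terms. In particular, a framed extension over $k$ is the same as a
nonnegatively filtered algebra $A$ with a graded embedding $\gr A\subset B$ of finite codimension.

Fix the function $h(j)=\chi(X,\OO(jY))$. Let $\EE$ and $\wt\EE$ be the stacks of extensions and of
framed extensions with this function. The group $\G_m$ acts on $\wt\EE$ by $(X,v)\mapsto(X,tv)$,
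and $\EE=[\wt\EE/\G_m]$.

\begin{lem}\label{bound-lem}
There is $e>0$ such that on every geometric fiber $N^e$ is globally generated, and the following
hold with $q=2e$.

\noindent
(i) A graded subalgebra $G\subset B$ with $\dim G_{\le j}=h(j)$ for $j\gg0$ contains $B_{\ge e}$.

\noindent
(ii) For every extension, $H^i(X,\OO(jY))=0$ for $i>0$, $j\ge e-1$.

\noindent
(iii) For every extension, $F_j=F_eF_{j-e}$ for $j\ge3e$. Hence $F_{aq}=(F_q)^a$ for $a\ge1$.
\end{lem}

\begin{proof}
Since $S$ is quasicompact, we can choose $r$ and $j_0$ such that on all fibers $N^r$ is globally
generated, and for $j\ge j_0$ one has $H^{>0}(N^j)=0$ and $B_rB_j=B_{j+r}$. The codimension of $G$
equals $\dim B_{\le j_0}-h(j_0)$, so it is bounded by some $\delta$ independent of the fiber. Take
for $e$ a multiple of $r$ with $e\ge j_0+(2\delta+1)r$.

Let $j\ge e$. For at least one $i\in[1,2\delta+1]$ we have both $G_{ri}=B_{ri}$ and
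$G_{j-ri}=B_{j-ri}$. Hence $G_j=B_j$, which proves (i). By (i) applied to $\gr A$, the maps
$H^i(X,\OO((j-1)Y))\to H^i(X,\OO(jY))$ are bijective for $i>0$ and $j\ge e$. So (ii) follows from
Serre vanishing. Finally, for $j\ge 3e$ the space $F_eF_{j-e}$ contains $F_{j-e}$, and it contains
elements with any leading term in $B_i=B_eB_{i-e}$ for $j-e<i\le j$. This proves (iii).
\end{proof}

Thus, in any family, the $F_j$ with $j\ge e-1$ are vector bundles compatible with base change, and
$F_j/F_{j-1}=\pi_*N^j\otimes\psi^{-j}$ for $j\ge e$.

\begin{prop}
The stacks $\wt\EE$ and $\EE$ are algebraic, of finite type and with affine diagonal over $S$.
\end{prop}

\begin{proof}
Proper cyclotomic stacks with a polarizing line bundle form an algebraic stack locally of finite
type over $\Z$ \cite[Sec.\ 3]{AH}. It is locally a quotient of a locally closed subscheme of a
Hilbert scheme by an affine group, so its diagonal is affine. We obtain $\wt\EE$ by imposing open
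conditions, adding a section $x$ of the polarization, and adding an isomorphism of its polarized
zero locus with $(Y,N)$. These data are relatively representable, separated and of finite type.
By Lemma \ref{bound-lem}, the spaces $F_j$ with $e\le j<3e$ embed all our $X$ into one weighted
projective stack. Its Hilbert scheme with function $h$ is projective \cite[Sec.\ 2.2]{AH}, so
$\wt\EE$ is quasicompact.
\end{proof}

\subsection{Conical extensions}

Every subalgebra $A\subset B$ containing $B_{\ge j}$ for some $j$, filtered by $A\cap B_{\le j}$,
is a framed extension. An extension over $k$ is \emph{conical} if it is isomorphic to one of these.
For such $A$ let $\ini A\subset B$ be the graded subalgebra spanned by the \emph{lowest} homogeneous
components of the elements of $A$. It has the same codimension as $A$, so it contains $B_{\ge e}$
by Lemma \ref{bound-lem}(i). By descending induction on the degree, $A$ also contains $B_{\ge e}$.

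\begin{lem}\label{limit-lem}
Let $(X,v)$ be a framed extension over $k$. The family $(X,tv)$ extends over $t=\infty$ with the
fiber $\gr A$. If $X$ is conical, it extends over $t=0$ with the fiber $\ini A$.
\end{lem}

\begin{proof}
The first extension is given by the Rees algebra $\bigoplus F_jt^{-j}$ over $k[t^{-1}]$. If
$A\subset B$, then $(X,tv)$ corresponds to the image of $A$ under $\sum b_j\mapsto\sum t^jb_j$. The
limit of these subspaces in the Grassmannian of $B/B_{\ge e}$, as $t\to0$, is $\ini A$.
\end{proof}

For $G$ as in Lemma \ref{bound-lem}(i) set $w(G)=\sum_{j\ge0}(\dim G_{\le j}-h(j))$. We define
$$w(X)=w(\gr A),\qquad
w'(X)=\begin{cases}w(\ini A)&\text{if $X$ is conical},\\ \infty&\text{otherwise.}\end{cases}$$
Limits in $\wt\EE$ are unique by Proposition \ref{sep-prop} below, so $w'(X)$ does not depend on
the embedding $A\subset B$. We have $w(X)\le w'(X)$, because $A\cap B_{\le j}$ injects into the
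image of $A$ in $B/B_{>j}$.

\section{Degenerations of extensions}\label{deg-sec}

\subsection{Infinitesimal neighborhoods and separatedness}\label{nbhd-sec}

In this subsection the base is $k$ or a discrete valuation ring with residue field $k$. Let $B$ be
the ring of the closed fiber. Choose successively integers $m$, $l$, $l'$ such that:
\begin{enumerate}
\item[(a)] $m>q$, and $B$ has generators and relations in degrees $<m$;
\item[(b)] $l$ is a multiple of $e$ and $l\ge m+e$;
\item[(c)] $l'\ge l+q$, and for $C=B[x]/(x^m)$ with $\deg x=1$, the algebra $k\oplus C_{\ge l}$ has
generators and relations in degrees $<l'$.
\end{enumerate}
For $j\ge l$ we also write $C_j$ for the free module $\bigoplus_{0\le i<m}H^0(Y,N^{j-i})x^i$ over
the base.

Let $\V$ be the affine space of collections of linear maps
$$C_i\otimes C_j\to C_{i+j},\qquad C_j\to C_{j+1}\qquad(\text{all indices in }[l,l']),$$
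which differ from the standard product, respectively from multiplication by $x$, by terms of
strictly higher order in $x$. The origin $0\in\V$ is the standard collection. Let $\U$ be the group
of collections of automorphisms of the $C_j$, $l\le j\le l'$, which differ from the identity by
terms of strictly higher order in $x$. Give weight $i$ to a coefficient that raises the order by an
extra $i$. Then $\U$ and $\V$ are affine spaces with positive weights, and the natural action of
$\U$ on $\V$ is compatible with the weights.

For a framed extension and $j\ge l$ put
$$M_j=F_j/F_{j-m}=H^0(mY,\OO(jY)).$$
This module is filtered by the order of the pole, with the associated graded module $C_j$. After a
choice of splittings $M_j\simeq C_j$, the products and the maps $x:M_j\to M_{j+1}$ define a point
of $\V$. Changing the splittings changes this point by the action of $\U$.

\begin{lem}\label{finite-lem}
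The map $\U\times\V\to\V\times\V$, $(u,z)\mapsto(uz,z)$, is finite.
\end{lem}

\begin{proof}
By the graded Nakayama lemma, it suffices to show that any $u\in\U(k)$ fixing $0$ is trivial.
By (c), $u$ extends to a graded automorphism of $k\oplus C_{\ge l}$ which commutes with $x$ and is
the identity modulo $x$. The complement of the vertex in the spectrum of this algebra is
$P\times\Spec k[x]/(x^m)$, whose ring of functions is $C$. So $u$ extends to a graded automorphism
of $C$ which fixes $x$ and is the identity modulo $x$.

In degrees $<m$ the rings $C$ and $B[x]$ agree. By (a), the values of $u$ on the generators of $B$
therefore define a graded homomorphism $B\to B[x]$. Setting $x=1$ gives a translation of $B$. It is
trivial by sharpness, so $u=1$.
\end{proof}

\begin{prop}\label{sep-prop}
The diagonal of $\wt\EE$ over $S$ is finite.
\end{prop}

\begin{proof}
It is affine, so we have to check that it is proper. Take two framed extensions over a discrete
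valuation ring $R$, identified over the fraction field $K$. Choose splittings over $R$ for both.
The resulting points of $\V(R)$ differ by an element of $\U(K)$, which lies in $\U(R)$ by Lemma
\ref{finite-lem}. So the two extensions have the same lattices $M_l$ and $M_{l+q}$.

The multiplication map $F_q\to\Hom(M_l,M_{l+q})$ is injective on the closed fiber. Indeed, a
nonzero $f\in F_q$ has a nonzero leading term in some $B_i$ with $i\ge 0$. Its product with a
suitable element of $B_l$ is nonzero, of degree $l+i>l+q-m$. Therefore
$$F_q=\{f\in F_q\otimes K\ |\ fM_l\subset M_{l+q}\},$$
and the two lattices $F_q$ agree. By Lemma \ref{bound-lem}(iii), so do the two algebras $A$, and
hence the lattices $F_j=A\cap(F_j\otimes K)$.
\end{proof}

\begin{cor}\label{closed-cor}
The conical locus in $\EE$ is closed.
\end{cor}

\begin{proof}
Stratify $S$ so that all the $B_j$ form vector bundles. Over each stratum the conical locus is the
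image of the scheme of subalgebras of $B/B_{\ge e}$ of dimension $h(e-1)$. So it is constructible.

Now take a framed extension over $R$ with conical generic fiber. After extending $R$, this fiber is
given by a subalgebra $A_K\subset B_K$. Let $B_R=\bigoplus H^0(Y_R,N^j)$. The algebra $A_K\cap B_R$
is saturated in $B_R$ and contains $B_{R,\ge e}$, and $B_R\otimes k$ embeds in $B$. So
$A_K\cap B_R$ defines a framed extension over $R$ with conical closed fiber. By Proposition
\ref{sep-prop}, it is the given one.
\end{proof}

\subsection{Families of negative degree}

The next result is the source of both properness and positivity.

\begin{prop}\label{neg-prop}
Let $S=\Spec k$, and let $X$ be an extension over a smooth connected projective curve $T$. If
$\deg\psi<0$, then the geometric generic fiber of $X$ is conical.
\end{prop}

\begin{proof}
We are free to replace $T$ by a finite cover. Write $\cA=\bigcup F_j$ and
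$$\cR=\OO_T\oplus\bigoplus_{j\ge e}F_j,\qquad \cB=\bigoplus_jB_j\otimes\psi^{-j},\qquad
\cC=\cB[x]/(x^m).$$
Here $m,l,l'$ are chosen as in Section \ref{nbhd-sec}, with $m$ so large that $\cR$ locally has
generators and relations in degrees $<m-1$.

{\bf Step 1}. We show that after a finite cover the neighborhood $mY$ is standard. Let
$a=\dim\U$. By Lemma \ref{finite-lem}, the orbit map $u\mapsto u\cdot0$ is finite. So there are
homogeneous functions $\phi=(\phi_1,\ldots,\phi_a)$ of positive weights on $\V$ such that
$u\mapsto\phi(u\cdot0)$ is finite. By the graded Nakayama lemma, the map
$$\U\times\V\to\A^a\times\V,\qquad(u,z)\mapsto(\phi(uz),z),$$
is finite. By comparing dimensions, it is surjective.

Consider the $T$-scheme of splittings $M_j\simeq\cC_j$, $l\le j\le l'$. Locally it is $T\times\U$.
On this scheme a function of weight $i$ on $\V$ gives a section of $\psi^i$. We have just seen that
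the locus $\phi=0$ is finite and surjective over $T$. Replace $T$ by the normalization of a
dominating component of this locus. Then the splittings exist globally, and the coordinates on $\V$
become global sections of positive powers of $\psi$. These vanish, since $\deg\psi<0$.

So the splittings respect the products and $x$. By (c) they extend to a homomorphism
$\cC_{\ge l}\to\bigoplus_{j\ge l}M_j$ commuting with $x$. It is the identity on the associated
graded rings, so it is an isomorphism. Taking functions on the complement of the vertex, we get
$\bigoplus_j\pi_*\OO_{mY}(jY)\simeq\cC$.

{\bf Step 2}. Restriction to $mY$ now gives a graded homomorphism $\cR\to\cC$. Since $\cC$ and
$\cB[x]$ agree in degrees $<m$, it lifts to a graded homomorphism $\cR\to\cB[x]$ commuting with
$x$. Setting $x=1$, we get a filtered homomorphism $\cA\to\cB$ that preserves leading terms. In
particular it is injective, and $\cB/\cA$ is a coherent $\OO_T$-module.

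{\bf Step 3}. Let $I\subset\cA$ be the annihilator of $\cB/\cA$. It is an ideal in $\cB$, and
$\cB/I$ is coherent over $\OO_T$. Let $T'$ be the normalization of a component of $\Spec(\cB/I)$
dominating $T$. It is a complete curve, so the maps $B_j\otimes\psi^{-j}\to\OO_{T'}$ vanish for
$j>0$. Hence on the generic fiber $I$ is supported at the vertex. This means that the generic fiber
of $\cA$ contains all homogeneous elements of large degree.
\end{proof}

\begin{cor}\label{limit-cor}
Let $S=\Spec k$ and $(X,v)\in\wt\EE(k)$. Suppose that, after a finite extension of $k(t)$, the
family $(X,tv)$ extends over a place lying above $t=0$. Then $X$ is conical.
\end{cor}

\begin{proof}
Let $T$ be the smooth projective curve of the field extension. Glue the given model at this place
to the constant family $(X,v)$ over the rest of $T$. The section $v$ of $\psi$ has a pole and no
zeros, so Proposition \ref{neg-prop} applies.
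\end{proof}

\subsection{Models over a discrete valuation ring}

Fix a map $\Spec R\to S$ and a framed extension $(X,v)$ over the fraction field $K$. For $c\in\Q$,
a \emph{model of level $c$} is a framed extension over the ring of integers of a finite extension
of $K$, with generic fiber $(X,tv)$, where $\val(t)=c$. Its existence does not depend on the
choice of $t$. By Proposition \ref{sep-prop}, it is unique up to base change and rescaling the
framing by a unit.

\begin{prop}\label{level-prop}
There is $c^*\in\Q\cup\{\infty\}$ such that a model of level $c$ exists if and only if $c\le c^*$,
and its closed fiber is conical if and only if $c<c^*$. If $c^*=\infty$, then $X_{\ov K}$ is
conical.
\end{prop}

\begin{proof}
Let $\Sigma\subset\Q$ be the set of levels for which a model exists.

{\bf Step 1}. We check that $\Sigma$ is nonempty. The graded $R$-algebra $G=\gr A\cap B_R$ contains
$B_{R,\ge e}$, so it is finitely generated. Choose generators $g_i$ of degrees $d_i>0$ and finitely
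many homogeneous defining relations $\rho_\alpha$. Lift $g_i$ to $f_i\in F_{d_i}$. Then
$\rho_\alpha(f)=\rho'_\alpha(f)$ for some polynomials $\rho'_\alpha$ over $K$ of smaller weighted
degree.

If we replace $v$ by $tv$ and $f_i$ by $t^{-d_i}f_i$, the coefficients of $\rho'_\alpha$ get
multiplied by positive powers of $t^{-1}$. So we may assume that they lie in $R$. Filter
$R[f_i]\subset A$ by the weighted degree in the $f_i$. The associated graded ring is a quotient of
$G$, and the leading term map is a left inverse of the quotient map. So this ring is $G$. Since
$G\otimes k$ embeds in $B$, we have constructed a model.

{\bf Step 2}. Let $E$ be the coarse space of $\wt\EE\times_S\Spec R$. It is separated and of finite
type over $R$, and $\G_m$ acts on it. The map to the coarse space is proper, so the existence of
models and of limits can be tested in $E$. By Lemma \ref{limit-lem} and Corollary \ref{limit-cor},
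for a geometric point $z$ of $E$ the limit of $tz$ as $t\to\infty$ always exists, and the limit as
$t\to0$ exists if and only if $z$ is conical.

Embed $E$ as an open subspace of a proper algebraic space $\ov E$ over $R$ \cite{CLO}. The orbit of
$(X,v)$ defines a rational map $f:\P^1_R\dashrightarrow\ov E$, which can be resolved by blowing up
closed points. Perform only the toric blow-ups, that is, those at the nodes of the chain formed by
the closed fiber and the sections $t=\infty$ and $t=0$. We get a surface whose closed fiber is
supported on a chain of rational curves $D_1,\ldots,D_n$, such that $f$ is regular at the points
$$y_0=D_1\cap\{t=\infty\},\qquad y_i=D_i\cap D_{i+1},\qquad y_n=D_n\cap\{t=0\}.$$

The curves $D_i$ correspond to rational numbers $c_1<\cdots<c_n$. Put $c_0=-\infty$ and
$c_{n+1}=\infty$. A point $t\in\ov K^*$ with $c_i<\val(t)<c_{i+1}$ specializes to $y_i$. If
$\val(t)=c_i$, then the specializations of $ut$, for units $u$, sweep out
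$D_i\setminus\{y_{i-1},y_i\}$, and they tend to $y_i$ as the residue of $u$ tends to $0$. By further
toric blow-ups we can include any given rational number among the $c_i$. It follows that:
\begin{enumerate}
\item a rational $c\in(c_i,c_{i+1})$ is in $\Sigma$ if and only if $f(y_i)\in E$;
\item $c_i\in\Sigma$ if and only if $f$ maps the generic point of $D_i$ to $E$;
\item if $c_i\in\Sigma$, with closed fiber $z$, then $f|_{D_i}$ parametrizes the orbit of $z$. So
$f(y_{i-1})\in E$, and $f(y_i)\in E$ if and only if $z$ is conical.
\end{enumerate}

Since $E$ is open in $\ov E$, whenever $\Sigma$ meets an interval $(c_i,c_{i+1})$ it contains its
finite endpoints. Together with (3) and Step 1, this shows that $\Sigma$ is either $\Q$ or
$\Q\cap(-\infty,c_i]$ for some $i$. Set $c^*=\sup\Sigma$. The assertion about closed fibers follows
from (1) and (3). If $c^*=\infty$, then $f(y_n)\in E$, so the whole section $t=0$ maps to $E$. Thus
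the orbit of $(X,v)$ has a limit as $t\to0$, and $X_{\ov K}$ is conical.
\end{proof}

\section{Projectivity and GIT stabilities}\label{proj-sec}

\subsection{The master stack}

Let $\cP$ be the stack of pairs $(X,s)$, where $X$ is an extension and $s$ is a section of $\psi$
that does not vanish at the points where $X$ is conical. By Corollary \ref{closed-cor}, it is open
in the total space of $\psi$ over $\EE$. Its open substack $s\ne0$ is $\wt\EE$. Its closed substack
$s=0$ is the stack $\EE^{nc}$ of nonconical extensions.

\begin{prop}\label{proper-prop}
The stack $\cP$ is proper over $S$ and has finite diagonal.
\end{prop}

\begin{proof}
It is of finite type with affine diagonal over $S$, so it is enough to check the valuative criteria.
Take $(X,s)\in\cP(K)$, choose a framing $v$, and write $s=av$. In the model of level $c$, the
section $s$ is regular if and only if $c\le\val(a)$, and it is nonzero on the closed fiber if and
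only if $c=\val(a)$. By Proposition \ref{level-prop}, we get a point of $\cP$ precisely for
$$c=\min(c^*,\val(a)).$$
This number is finite, since $X$ is not conical when $a=0$. So a limit exists, and it is unique by
Proposition \ref{sep-prop}.
\end{proof}

\subsection{An ample line bundle}

We use Koll\'ar's ampleness lemma in the following form, which holds in any characteristic. It is
\cite[Lem.\ 3.9]{K-proj} applied to the quotient
$(\operatorname{Sym}^aV)^{\oplus n}\to\bigoplus_i\pi_*\OO_{Z_i}(a)$.

\begin{lem}\label{Kollar-lem}
Let $V$ be a nef vector bundle on a proper $k$-scheme $Z$, and let $Z_1,\ldots,Z_n\subset\P(V)$ be
closed subschemes flat over $Z$. Suppose that for each $z\in Z(k)$ the collection of fibers
$(Z_{i,z})$ has finitely many projective automorphisms, and is projectively equivalent to
$(Z_{i,z'})$ for only finitely many $z'$. Then $\bigotimes_i\det\pi_*\OO_{Z_i}(a)$ is ample for
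$a\gg0$.
\end{lem}

Writing line bundles additively, set
$$\kappa=qh(q)-\sum_{j=0}^{q-1}h(j),\qquad\DD=-\det F_q,\qquad\lambda=\kappa\psi-\DD.$$

\begin{prop}\label{ample-prop}
For rational $\theta>\kappa$, the class $\theta\psi-\lambda$ on the coarse space of $\cP$ is
relatively ample over $S^c$.
\end{prop}

\begin{proof}
Ampleness can be checked on the fibers and after a finite surjective map. So let $S=\Spec k$, and
let $Z\to\cP$ be a finite cover by a scheme.

{\bf Step 1}. The bundle $\psi$ is nef on $Z$. Indeed, if it had negative degree on a smooth
projective curve $T\to Z$, then $s$ would vanish on $T$. By Proposition \ref{neg-prop}, this
contradicts the definition of $\cP$.

Next, any line subbundle of $F_q|_T$ has a nonzero leading term map to $B_j\otimes\psi^{-j}$ for
some $j\ge0$, so it has degree $\le0$. Thus $F_q^\vee$ is nef. Exterior powers of a nef bundle are
nef \cite[Sec.\ 3]{K-proj}. Hence $\DD$ and $F_q\otimes\DD\simeq\bigwedge^{h(q)-1}F_q^\vee$ are nef.

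{\bf Step 2}. Choose linear forms $\ell_0,\ldots,\ell_b$ on $B_q$ in general position, where
$b=\dim B_q$. They give surjections $\ell_i:F_q\to\psi^{-q}$. Let $\epsilon$ be the composition
$$F_q\xrightarrow{\ \ell_0\ }\psi^{-q}\xrightarrow{\ s^q\ }\OO_Z\xrightarrow{\ 1\ }F_q.$$
We apply Lemma \ref{Kollar-lem} to $V=(F_q\oplus F_q)\otimes\DD$ and the following subschemes. The
first is $\Proj\bigoplus_aF_{aq}\subset\P(F_q)$, embedded by means of the first projection. The
others are the linear subspaces defined by these subbundles of $F_q\oplus F_q$: the two summands,
the diagonal, the graph of $\epsilon$, and the subbundles $\OO_Z\cdot1$ and $\ker\ell_i$ of the
first summand.

Consider a projective equivalence between the collections of $(X,s)$ and $(X',s')$. It has the form
$(\gamma,\gamma)$ for an isomorphism $\gamma:F_q\to F'_q$, which we normalize by $\gamma(1)=1$. Then
$\gamma$ extends to an isomorphism $A\to A'$ preserving the $F_{aq}$. It preserves every $F_j$,
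because $\gr A$ is reduced and so $F_j=\{f\ |\ f^q\in F_{jq}\}$. Since $\gamma$ preserves the
$\ker\ell_i$, we can identify $\psi$ with $\psi'$ so that the induced graded automorphism of $B$ is
trivial on $B_q$. Compatibility with $\epsilon$ then gives $s^q=(s')^q$.

The ring $B$ is reduced and finite over $k[B_q]$, so only finitely many of its automorphisms are
trivial on $B_q$. Hence there are finitely many possibilities for $(X',s')$, given $(X,s)$. As the
points of $\cP$ have finite automorphism groups, there are also finitely many possibilities for
$\gamma$. So the lemma applies.

{\bf Step 3}. The bundle $\det F_{aq}$ differs from $\det F_q$ by a power of $\psi$. So all the
determinants in Lemma \ref{Kollar-lem} are linear combinations of $\DD$ and $\psi$, and some linear
combination of $\DD$ and $\psi$ is ample. Since both are nef, every combination with positive
coefficients is ample. It remains to note that $\theta\psi-\lambda=\DD+(\theta-\kappa)\psi$.
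\end{proof}

Restricting to the closed substack $s=0$, we obtain the basic result.

\begin{thm}\label{main-thm}
Let $(Y,N)$ be a flat proper family of sharp polarized varieties over $S$, and fix $h$. Then the
stack $\EE^{nc}$ of nonconical extensions is proper over $S$ and has finite diagonal. Its coarse
space is projective over $S^c$, and $\theta\psi-\lambda$ is relatively ample for $\theta>\kappa$.
\end{thm}

\subsection{Geometric characterization of stabilities}

For $\theta\in\Q$, call an extension \emph{$\theta$-semistable} if
$$w(X)\le\theta\le w'(X),$$
and \emph{$\theta$-stable} if both inequalities are strict.

\begin{thm}\label{GIT-thm}
Let $\G_m$ act on the coarse space of $\cP$ by rescaling $s$. For every $\theta\in\Q$ there is a
relatively ample linearization whose semistable (resp., stable) points are exactly the framed
$\theta$-semistable (resp., $\theta$-stable) extensions. The GIT quotient $E^\theta$ is projective
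over $S^c$, with the relatively ample class $\theta\psi-\lambda$.

For $\theta\notin\Z$, the $\theta$-stable extensions form an open substack of $\EE$ which is proper
over $S$, has finite diagonal, and has the coarse space $E^\theta$. For $\theta>\kappa$ this
substack is $\EE^{nc}$. For $\theta\in\Z$ there are projective morphisms
$$E^{\theta-1/2}\to E^\theta\leftarrow E^{\theta+1/2}.$$
\end{thm}

\begin{proof}
Line bundles pulled back from $\EE$ are naturally linearized, with weight $0$ along the fixed locus
$s=0$. At the fixed point given by a graded subalgebra $G\subset B$, the group acts on $\psi$ with
weight $-1$ and on $G_j$ with weight $j$. So the weight of $\det F_q$ is
$$\sum_{j\le q}j\dim G_j=qh(q)-\sum_{j<q}\dim G_{\le j}=\kappa-w(G).$$
In particular, $w(G)<\kappa$, and $\lambda$ has weight $-w(G)$.

Choose a rational $\Theta>\max(\kappa,\theta)$, and twist the ample class $\Theta\psi-\lambda$ by
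the rational character $\Theta-\theta$. The weights become $w(G)-\theta$ at $G$, and
$\Theta-\theta>0$ along $s=0$. Over $s\ne0$, the section $s$ identifies this linearized class with
$\theta\psi-\lambda$.

By the Hilbert--Mumford criterion, a point is semistable (resp., stable) if and only if $0$ lies in
the closed (resp., open) interval between the weights at the two limits of its orbit. So the points
with $s=0$ are unstable. Let $s\ne0$. By Lemma \ref{limit-lem}, the weight at the limit
$t\to\infty$ is $w(X)-\theta$. If $X$ is conical, the weight at the other limit is $w'(X)-\theta$.
Otherwise the other limit is $(X,0)$, where the weight is positive. This is the stated criterion.

The remaining assertions are standard properties of GIT quotients by $\G_m$, together with the
properness of the map from $\wt\EE$ to its coarse space. Since $w$ and $w'$ take values in
$\Z\cup\{\infty\}$, there are no strictly semistable points for $\theta\notin\Z$.
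\end{proof}

\section{Connection to $\ZZ$-stability}

\subsection{Curves}

Assume that $n\ge1$ and $2g-2+n>0$, and let $\ZZ$ be the extremal assignment of unmarked
components. We need the following facts from \cite[Sec.\ 1.1, Thm.\ 1.9]{Smyth}. The $\ZZ$-stable
curves form a proper stack $\ov\MM_{g,n}(\ZZ)$ over $\Z$, which has finite diagonal and contains
$\MM_{g,n}$. A $\ZZ$-stable curve is reduced and connected, its marked points are smooth and
distinct, and every component contains one of them. Every rational component of the normalization
has at least three \emph{distinguished} points, that is, points lying over marked or singular
points.

\begin{prop}\label{curve-prop}
(i) For a $\ZZ$-stable curve, the pair $(C,\OO(p_1+\cdots+p_n))$ is sharp.

\noindent
(ii) The coarse space of $\ov\MM_{g,n}(\ZZ)$ is projective over $\Z$.
\end{prop}

\begin{proof}
(i) Otherwise Lemma \ref{sharp-lem} gives a rational component with one marked point, whose
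normalization has at most one point over the singular locus.

(ii) We first show that the cotangent lines $\psi_i$ at the marked points are nef over $k$. Suppose
that in a family over a smooth projective curve $T$ we have $p_i^2>0$. After a finite base change,
the component of the generic fiber containing $p_i$ has smooth normalization $C'$, with rational
distinguished points. Let $W$ be a resolution of the corresponding component of the total space,
which is an isomorphism near $p_i$.

If $C'$ has positive genus, we may assume that the relatively minimal model of $W$ is semistable.
Contractions do not decrease $p_i^2$, while sections of a semistable family of positive genus have
square $\le0$. So $C'$ has genus $0$. Contract all the fiber components not meeting $p_i$. We get a
$\P^1$-bundle with $p_i^2>0$ and with two distinct sections disjoint from $p_i$, given by two other
distinguished points. By the Hodge index theorem these two sections are numerically equal and have
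negative square. This is impossible.

Now we argue as in Proposition \ref{ample-prop}. Let $F=\pi_*\OO(q\sum p_i)$ with $q\gg0$. Leading
terms take values in $\bigoplus_i\psi_i^{-j}$ with $j\ge0$, so $F^\vee$ is nef. Apply Lemma
\ref{Kollar-lem}, on a finite cover of the stack, to $V=F\otimes\det F^\vee$, the universal curve
and its $n$ sections. We find that a linear combination of the nef classes $\det F^\vee$ and
$\psi_i$ is ample. So their sum is ample on every geometric fiber over $\Spec\Z$.
\end{proof}

\subsection{Stable ladders}

The next lemma allows us to iterate Theorem \ref{main-thm}.

\begin{lem}\label{iterate-lem}
Let $X$ be an extension of a sharp polarized variety $(Y,N)$ over $k$.

\noindent
(i) If $X$ is not conical, then $(X,\OO(Y))$ is sharp.

\noindent
(ii) If $X\setminus Y$ is smooth, then $X$ is not conical.
\end{lem}

\begin{proof}
(i) Let $u$ be a translation of $\cR=\bigoplus_{j\ge0}F_j$. Then $u(x)=x+c$ with $c\in k$. If
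$c\ne0$, we can replace $u$ by some $u_t$ and assume that $c=-1$. Then $u$ induces a filtered
isomorphism
$$\gr A=\cR/(x)\to\cR/(x-1)=A$$
preserving leading terms. So $X$ is conical, contrary to the assumption.

Thus $c=0$, and the $u_t$ induce automorphisms of the framed extension $A=\cR/(x-1)$. By
Proposition \ref{sep-prop}, these are independent of $t$. In other words, for $f\in F_j$ the element
$\sum_it^{j-i}u(f)_i$ of $A$ is independent of $t$. Hence $u(f)_i=0$ for $i<j$, and $u=1$.

(ii) Suppose $X$ is conical. Since $A$ is normal and $B$ is finite and birational over it, $A=B$. A
smooth positively graded algebra is a polynomial ring, and so it has nontrivial translations.
\end{proof}

Let $h$ be a numerical polynomial of degree $d\ge1$. Define $h_d=h$ and
$h_{i-1}(j)=h_i(j)-h_i(j-1)$, and write $h_1(j)=nj+1-g$. Assume that $n\ge 1$, $g\ge0$ and
$2g-2+n>0$.

A \emph{family of stable ladders} with Hilbert polynomial $h$ is a chain
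$X_0\subset\cdots\subset X_d$ of the following form. The scheme $X_1$ is a family of $\ZZ$-stable
curves with the marked divisor $X_0=p_1+\cdots+p_n$. For $i\ge2$, the scheme $X_i$ is an extension
of $(X_{i-1},\OO(X_{i-2}))$ with Hilbert polynomial $h_i$ and with nonconical fibers. Over $k$ this
is the notion from the Introduction, with $L=\OO(X_{d-1})$. Let $\ov\LL_h$ be the stack of these
families.

\begin{thm}\label{ladder-thm}
The stack $\ov\LL_h$ is algebraic and proper over $\Z$, with finite diagonal, and its coarse space
is projective over $\Z$. The ladders in which all the $X_i$ are smooth are stable and form an open
substack. Forgetting the top member gives a tower of proper morphisms
$$\ov\LL_{h_d}\to\ov\LL_{h_{d-1}}\to\cdots\to\ov\LL_{h_1}=\ov\MM_{g,n}(\ZZ).$$
\end{thm}

\begin{proof}
We show by induction that $\ov\LL_{h_i}$ is proper with finite diagonal and projective coarse
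space, and that the fibers of the universal pair $(X_i,\OO(X_{i-1}))$ are sharp. For $i=1$ this is
Proposition \ref{curve-prop}. The stack $\ov\LL_{h_{i+1}}$ is $\EE^{nc}$ for the universal pair over
$S=\ov\LL_{h_i}$. So the induction step follows from Theorem \ref{main-thm} and Lemma
\ref{iterate-lem}(i). Smooth ladders are stable by Lemma \ref{iterate-lem}(ii) and the same
induction.
\end{proof}

Thus the closure of the smooth locus in $\ov\LL_h$ is a modular compactification of the stack of
smooth ladders, with a projective coarse space. The valuative criteria give a stable reduction
theorem which holds in every dimension and in every residue characteristic.

\begin{cor}
Let $K$ be the fraction field of any discrete valuation ring $R$. Let $X\subset\P^r_K$ be a smooth
geometrically connected variety of dimension $d\ge1$ and degree $\ge3$, with a flag of smooth linear
sections of all dimensions. Then, over a discrete valuation ring dominating $R$ in a finite
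extension of $K$, this flag extends to a family of stable ladders, and the extension is unique. In
particular, all the members of the flag acquire reduced closed fibers simultaneously.
\end{cor}

\subsection{Surfaces over Deligne--Mumford stable curves}\label{surf-sec}

When the canonical class is proportional to the polarization, the marked points can be omitted.
Fix $g\ge2$ and positive integers $a,b$. Let $\ov\MM_g^{\,b/a}$ be the stack of triples consisting
of an unmarked twisted curve $C$ whose coarse curve is stable of genus $g$, a line bundle $N$ on
which the stabilizers of $C$ act faithfully, and an isomorphism $N^a\simeq\omega_C^b$.

The main theorem of \cite{AOV} says that twisted stable maps to a tame stack form a stack which is
proper and quasi-finite over the stack of stable maps to its coarse space. Apply this to the gerbe
of $a$-th roots of $\omega^b$ on the universal curve over $\ov\MM_g$. We see that
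$\ov\MM_g^{\,b/a}$ is proper and quasi-finite over $\ov\MM_g$ over all of $\Spec\Z$. So it has
finite diagonal and a projective coarse space.

\begin{thm}\label{surface-thm}
Fix $\chi\in\Z$. The nonconical extensions $X$ of the universal pair $(C,N)$ over
$\ov\MM_g^{\,b/a}$ with $\chi(\OO_X)=\chi$ form a proper stack over $\Z$ with finite diagonal. Its
coarse space is projective and maps to $\ov M_g$.

This space has an open subset whose geometric points are the isomorphism classes of all pairs
$(X,C)$ of the following kind: $X$ is a projective surface with at most Du Val singularities and
$\chi(\OO_X)=\chi$, and $C\subset X$ is a smooth ample Cartier divisor of genus $g$ with
$\OO(aC)|_C\simeq\omega_C^b$.
\end{thm}

\begin{proof}
The pairs $(C,N)$ are polarized varieties in our sense. They are sharp by Lemma \ref{sharp-lem},
since each rational component of the normalization has at least three points over the nodes. The
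function $h$ is determined by $\chi$ and $(C,N)$. So the first part follows from Theorem
\ref{main-thm}.

A normal conical extension of a smooth curve is the cone itself. For $g\ge2$ its vertex is neither
smooth nor Du Val, so all the pairs in the statement are nonconical. They are singled out by open
conditions. Finally, the isomorphism $N^a\simeq\omega_C^b$ is unique up to an automorphism of $N$,
so each pair gives exactly one point.
\end{proof}

\begin{rem}
Canonical models of surfaces of general type with $C\in|mK_X|$ correspond to $(a,b)=(m+1,m)$. K3 and
abelian surfaces with any smooth ample curve correspond to $(1,1)$. Del Pezzo surfaces with
$C\in|-mK_X|$, $m\ge2$, correspond to $(m-1,m)$. By Lemma \ref{iterate-lem}, this construction can
also be iterated. It gives projective compactifications, lying over $\ov M_g$, of the moduli of
canonically polarized manifolds of any dimension with a smooth flag of $m$-canonical sections ending
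in a curve.
\end{rem}

\end{document}
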